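\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}\newcommand{\U}{\mathbb U}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\LX}{\mathcal X}\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm i}\newcommand{\bt}{\mathbf t}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\hcap}{hcap}\DeclareMathOperator{\im}{Im}

\title{Conformal restriction: the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the conformal restriction measures on random sets that join finitely many boundary and interior points of a simply connected domain, with at least one point on the boundary. They are described by exponents and a partition function. We give a necessary and sufficient condition on the partition function, and we find the exact range of the exponents.
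\end{abstract}

\section{Introduction}

Conformal restriction measures have been classified for three configurations of marked points: two boundary points \cite{LSW}, one boundary point and one interior point \cite{Wu}, and three boundary points \cite{Qian}. None of these configurations has conformal moduli. The aim of this paper is to give the classification for any number of marked points.

Fix $n\ge1$ and $m\ge0$ with $n+m\ge2$. We work in the upper half-plane $\HH$. The marked points are $n$ boundary points $x_1<\dots<x_{n-1}<x_n=\infty$ and $m$ distinct interior points $z_1,\dots,z_m$. Let $\LX$ be the set of configurations $\omega=(x_1,\dots,x_{n-1},z_1,\dots,z_m)$. Let $\Omega_\omega$ be the set of compact connected $K\subset\overline\HH\cup\{\infty\}$ that have connected complement in the sphere, contain all the marked points, and meet $\R\cup\{\infty\}$ only at $x_1,\dots,x_n$.

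A \emph{hull} is a compact set $A=\overline{A\cap\HH}$ such that $\HH\setminus A$ is simply connected. We write $g_A$ for the conformal map from $\HH\setminus A$ onto $\HH$ with $g_A(z)-z\to0$ at infinity. A \emph{restriction family} is a collection of probability measures $\PP_\omega$ on $\Omega_\omega$, $\omega\in\LX$, with two properties:
\begin{itemize}
\item If $K$ has law $\PP_\omega$, $r>0$ and $b\in\R$, then $rK+b$ has law $\PP_{r\omega+b}$.
\item If the hull $A$ avoids $\omega$, then $\PP_\omega[K\cap A=\emptyset]>0$, and given this event $g_A(K)$ has law $\PP_{g_A\omega}$.
\end{itemize}
Conformal maps carry such a family to any simply connected domain. We assume no regularity in $\omega$, not even measurability.

By \emph{data} we mean real exponents $\beta_j$ ($j\le n$), $\alpha_i,\sigma_i$ ($i\le m$) and $\theta_{il}$ ($i<l\le m$), together with a continuous \emph{partition function} $Z:\LX\to(0,\infty)$ such that
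\begin{equation}\label{homog}
Z(r\omega+b)=r^\delta Z(\omega),\qquad \delta=\beta_n-\sum_{j<n}\beta_j-\sum_i\alpha_i .
\end{equation}
Put $Q_A(a,b)=(g_A(a)-g_A(b))/(a-b)$ and $Q_A(a,a)=g_A'(a)$. We always use the branch of $\log Q_A$ that vanishes at infinity. To the data we associate
\begin{equation}\label{F}
F_\omega(A)=\prod_{j<n}g_A'(x_j)^{\beta_j}\prod_i|g_A'(z_i)|^{\alpha_i}e^{\sigma_i\arg g_A'(z_i)}\prod_{i<l}e^{\theta_{il}\arg Q_A(z_i,z_l)}\;\frac{Z(g_A\omega)}{Z(\omega)} .
\end{equation}

The notation $a\in\omega$ means that $a$ is one of the $N=n-1+2m$ points $x_j$ ($j<n$), $z_i$, $\bar z_i$. Their weights are $h_{x_j}=\beta_j$, $h_{z_i}=(\alpha_i-\ii\sigma_i)/2$ and $h_{\bar z_i}=\overline{h_{z_i}}$. The function $\tilde Z=Z\exp\sum_{i<l}\theta_{il}\arg(z_i-z_l)$ is locally defined up to a positive factor. For distinct real $y_1,y_2,\dots\notin\omega$, set $B_0=\tilde Z$ and
\begin{equation}\label{B}
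B_k(\omega;y_1,\dots,y_k)=\sum_{a\in\omega\cup\{y_1,\dots,y_{k-1}\}}\Big(\frac{h_a}{(y_k-a)^2}+\frac{\partial_a}{y_k-a}\Big)B_{k-1},\qquad h_{y_l}=2,
\end{equation}
where $\partial_{z_i}$ and $\partial_{\bar z_i}$ are the Wirtinger derivatives.

\begin{theorem}\label{main}
\begin{enumerate}
\item (Characterization). For every restriction family there are data such that $\PP_\omega[K\cap A=\emptyset]=F_\omega(A)$ for all $\omega$ and all hulls $A$ avoiding $\omega$. The data are unique up to a constant factor in $Z$, they determine the family, and $Z$ is smooth.
\item (Partition functions). Data with smooth $Z$ come from a restriction family if and only if:
\begin{itemize}
\item[(P)] $B_k\ge0$ everywhere, for every $k$;
\item[(V)] $F_\omega(\gamma[0,t])\to0$ as $t\to1$, for every $\omega$ and every crosscut $\gamma:[0,1]\to\overline\HH$ that avoids the marked points and separates two of them.
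\end{itemize}
\item (Existence). A restriction family with given exponents exists if and only if $\beta_j\ge5/8$ for all $j$ and, writing $u_j=\sqrt{24\beta_j+1}-1$ and $u=u_1+\dots+u_n$,
\[
\begin{array}{ll}
m=0,\ n=2: & \beta_1=\beta_2;\\[2pt]
m=0,\ n\ge3: & u\ge10\ \text{ and }\ u_j\le\sum_{l\ne j}u_l\ \text{ for all }j;\\[2pt]
m=1: & \alpha_1\le (u^2-4)/48-12\sigma_1^2/u^2;\\[2pt]
m\ge2: & \text{no further condition.}
\end{array}
\]
\end{enumerate}
\end{theorem}

In terms of Brownian intersection exponents, the polygon inequality for $m=0$ says that each $\beta_j$ is at most the half-plane exponent $\tilde\xi$ of the other ones, and $(u^2-4)/48$ is the whole-plane exponent $\xi(\beta_1,\dots,\beta_n)$. Since $\beta_j\ge5/8$ means $u_j\ge3$, the condition $u\ge10$ matters only for $n=3$. Thus five boundary points can be joined with all exponents equal to $5/8$, although three cannot.

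The case $(n,m)=(2,0)$ is due to Lawler, Schramm and Werner \cite{LSW}, and the case $(3,0)$ to Qian \cite{Qian}. We use the former, and the necessity half of the latter. The existence half of Qian's theorem receives a new proof. The case $(1,1)$ with $\sigma_1=0$ is Wu's theorem \cite{Wu}. The exponent $\sigma_1$ is absent from \cite{Wu} because the proof there uses a left--right symmetry. Radial SLE$_{8/3}$ with spiral (see \cite{HPW}) does not have this symmetry.

\medbreak
Qian \cite{Qian} points out that for $n\ge4$ the restriction families form an infinite-dimensional set. For boundary points, Dub\'edat \cite{Dub} studied the functional equation \eqref{comm} below, and showed that arbitrary smooth functions of the cross-ratios give solutions. The question of which solutions correspond to random sets appears to have remained open. The recursion \eqref{B} is the Ward identity that Friedrich and Werner \cite{FW} derived in the chordal case. That positivity of the $B_k$ is also sufficient seems to be new even there. When $m=1$, all $\beta_j=5/8$ and $\alpha_1$ is maximal, the measure that we construct is the multiradial SLE$_{8/3}$ with spiral of Huang, Peltola and Wu \cite{HPW}. The recent uniqueness results for non-zero central charge \cite{CG,Xie} concern loops and the three configurations without moduli.

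Sections \ref{sec:char}, \ref{sec:pos} and \ref{sec:range} prove the three parts of the theorem in order.

\section{Preliminaries}

\subsection{Hulls}

We normalize capacity by $g_A(z)=z+\hcap(A)/z+\cdots$. If $y\in\R$, $A\subset B(y,r)$ and $|z-y|\ge2r$, then \cite[Section 3.4]{Law}
\begin{equation}\label{small}
\Big|g_A(z)-z-\frac{\hcap(A)}{z-y}\Big|\le\frac{Cr\hcap(A)}{|z-y|^2}.
\end{equation}
By reflection, $g_A$ is univalent on the complement of $A$ and its mirror image. It follows that $\log Q_A$ is single-valued there. The product $AA'$ of two hulls is defined by $g_{AA'}=g_{A'}\circ g_A$. A \emph{slit} is a hull that is a simple arc with one endpoint on $\R$ and its other points in $\HH$. The vertical slit at $y$ with capacity $t$ is $S^y_t$, and its map is $G^y_t(z)=y+\sqrt{(z-y)^2+2t}$.

We say that $A_k\to A$ \emph{inside} a hull $A^*$ if all these hulls lie in $A^*$ and $g_{A_k}^{-1}\to g_A^{-1}$ locally uniformly in $\HH$. Then $g_{A_k}\to g_A$ locally uniformly off $A^*$ and its mirror image. A function of the hulls avoiding $\omega$ is called \emph{continuous} if it respects this convergence whenever $A^*$ avoids $\omega$. For any data, $F_\omega$ is continuous and
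\begin{equation}\label{cocycle}
F_\omega(AA')=F_\omega(A)\,F_{g_A\omega}(A').
\end{equation}
Every hull $A$ avoiding $\omega$ is a decreasing limit of hulls $A^\eps$ that avoid $\omega$, contain a neighbourhood of $A$ in $\overline\HH$, and are bounded by finitely many disjoint polygonal crosscuts with rational vertices. Each $A^\eps$ is a limit, inside $A^\eps$, of products of slits.

We give $\Omega_\omega$ the Borel $\sigma$-field of the spherical Hausdorff metric. As in \cite{LSW,Wu}, the events $\{K\cap A=\emptyset\}$ and the empty event form a generating $\pi$-system. So a law on $\Omega_\omega$ is determined by its \emph{avoidance function} $A\mapsto\PP[K\cap A=\emptyset]$. In particular, if each $F_\omega$ is the avoidance function of a law on $\Omega_\omega$, then by \eqref{homog} and \eqref{cocycle} these laws form a restriction family. To \emph{fill} a continuum in $\overline\HH\cup\{\infty\}$ is to add to it all complementary components except the one containing the lower half-plane. This does not change the hulls that it avoids.

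\begin{lemma}\label{closure}
Let $F$ be a continuous function of the hulls avoiding $\omega$, with $F(\emptyset)=1$. Let $K_k$ be random continua in $\overline\HH\cup\{\infty\}$ whose distance to each marked point tends to $0$. If $\PP[K_k\cap A=\emptyset]\to F(A)$ for all $A$ avoiding $\omega$, then $F$ is the avoidance function of a law on $\Omega_\omega$.
\end{lemma}

\begin{proof}
Let $K$ be a subsequential limit in law for the Hausdorff metric. It is a continuum containing the marked points. Avoiding a compact set is an open condition, and avoiding an open set is a closed one. Hence $F(A^\eps)\le\PP[K\cap A=\emptyset]\le F(A)$, and continuity gives $\PP[K\cap A=\emptyset]=F(A)$. If $J\subset\R$ is a compact interval avoiding $\omega$, then $F(J\times[0,\eps])\to1$, so $K\cap J=\emptyset$ a.s. It remains to fill $K$.
\end{proof}

\subsection{Chordal and trichordal restriction samples}\label{sec:known}

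We use the following results from \cite{LSW}. A law on the sets joining $0$ to $\infty$ with avoidance function $g_A'(0)^\beta$ exists if and only if $\beta\ge5/8$. It is invariant under dilations and under $z\mapsto-1/z$. For $\beta=5/8$ it is the law of chordal SLE$_{8/3}$. For every $\beta\ge0$ there is a \emph{one-sided} sample. This is a connected closed set that meets $\R$ exactly in $(-\infty,0]$, and that avoids each hull $A$ with $A\cap\R\subset(0,\infty)$ with probability $g_A'(0)^\beta$.

From \cite[Theorem 1.2]{Qian} we use the following. Suppose that a law on the sets joining $0,1,\infty$ has avoidance function
\begin{equation}\label{tri}
g_A'(0)^{\beta_1}g_A'(1)^{\beta_2}\big(g_A(1)-g_A(0)\big)^{\beta_3-\beta_1-\beta_2}.
\end{equation}
Then all $\beta_j\ge5/8$, each of $u_1,u_2,u_3$ is at most the sum of the other two, and $u_1+u_2+u_3\ge10$.

\subsection{Loops}

Let $\nu$ be Werner's measure on simple loops \cite{Wer08}. A conformal map from $D$ onto $D'$ sends $\nu$ restricted to the loops in $D$ to $\nu$ restricted to the loops in $D'$. Every annulus contains a positive mass of non-contractible loops. With a suitable normalization, the mass of the loops in $\HH$ that surround $z$ and leave a simply connected domain $D\ni z$ is the logarithm of the ratio of the conformal radii of $\HH$ and $D$ at $z$. For $D=\HH\setminus A$ this equals
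\begin{equation}\label{loops}
\log\big(|g_A'(z)|\im z/\im g_A(z)\big).
\end{equation}

\subsection{SLE with force points}\label{sec:sle}

We need chordal SLE$_{8/3}(\underline\rho)$ with boundary force points of weights $\rho_j\ge0$. We also need its radial version with spiral, whose driving angle in the unit disc $\U$ satisfies
\[
d\vartheta=\sqrt{8/3}\,dB+\sum_j\frac{\rho_j}2\cot\Big(\frac{\vartheta-\vartheta_j}2\Big)dt+\mathrm{const}\cdot dt .
\]
Each is a simple curve that converges to its target and touches the boundary only at its endpoints. See \cite{MS} for the chordal case and \cite[Appendix A]{HPW} for the radial case. A force point of positive weight may also start immediately next to the starting point. It separates from the driving function instantly, so the same properties hold.

\section{Characterization}\label{sec:char}

In this section we prove the first part of Theorem \ref{main}. As in \cite{Wu,Dub}, the proof goes through a commutation relation for the rate at which small hulls are hit. We average over $\omega$ throughout, and obtain regularity only at the end, from positivity.

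Fix a restriction family, and let $c(A)$ be the function $\omega\mapsto-\log\PP_\omega[K\cap A=\emptyset]$. We view $\LX$ as a connected open subset of $\R^N$, and treat measures and distributions on it as generalized functions. For a test function $\varphi$, define $g_*\varphi$ by $\la f\circ g,\varphi\ra=\la f,g_*\varphi\ra$. The restriction property gives
\begin{equation}\label{add}
c(AA')=c(A)+c(A')\circ g_A .
\end{equation}

For real $y\notin\omega$, let $V_y=\sum_{a\in\omega}(a-y)^{-1}\partial_a$. Cauchy matrices are invertible, so $V_{y_1},\dots,V_{y_N}$ form a basis of the tangent space whenever the $y_l$ are distinct. Given $\omega_*$, fix such points and put $A(s)=S^{y_1}_{s_1}\cdots S^{y_N}_{s_N}$. The map $(s,\omega)\mapsto g_{A(s)}\omega$ is smooth near $(0,\omega_*)$, and its $s$-derivatives at $s=0$ are the $V_{y_l}$. Hence, for small $\eps$ and for $\omega$ near $\omega_*$,
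\begin{equation}\label{control}
s\mapsto g_{A(s)}\omega\ \text{ and }\ s\mapsto g_{A(s)}^{-1}\omega\ \text{ are diffeomorphisms from $(0,\eps)^N$ onto open sets.}
\end{equation}

\begin{lemma}\label{cont}
The function $c(A)$ is Borel and locally bounded on the set of configurations that avoid $A$. If $A_k\to A$ inside $A^*$, then $c(A_k)\to c(A)$ in $L^1_{\rm loc}$ on the set of configurations that avoid $A^*$.
\end{lemma}

\begin{proof}
Given $\omega_*$, take a small $s_*\in(0,\eps)^N$ and put $\omega_0=g_{A(s_*)}^{-1}\omega_*$. Every $\omega$ near $\omega_*$ equals $g_{A(s)}\omega_0$ with $s$ smooth in $\omega$, and
\[
\PP_\omega[K\cap A=\emptyset]=\PP_{\omega_0}[K\cap A(s)A=\emptyset]\,\big/\,\PP_{\omega_0}[K\cap A(s)=\emptyset].
\]
The hulls $A(s)A$ and $A(s)$ are Hausdorff continuous in $s$. By Fatou's lemma, the numerator and the denominator are lower semicontinuous. They are also positive, and the first claim follows.

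For the second claim we work in a small ball $U\subset\LX$. There $0\le c(A_k)\le c(A^*)$ is bounded, so it suffices to prove that the avoidance probabilities converge in $L^1(U)$. A set $K\in\Omega_\omega$ that avoids $A$ also avoids $A_k$ for large $k$. Hence $\liminf\PP_\omega[K\cap A_k=\emptyset]\ge\PP_\omega[K\cap A=\emptyset]$.

The sets $g_{A_k}(\HH\cap A\setminus A_k)$ are bounded, leave every compact subset of $\HH$, and stay away from the images of the real marked points. So for large $k$ they lie in $T_\eps=J\times[0,\eps]$. Here $J$ is a fixed finite union of compact intervals that avoids all configurations in a neighbourhood $U'$ of $g_A(\overline U)$. The Jacobians of $\omega\mapsto g_{A_k}\omega$ are bounded below, so for large $k$
\[
\int_U\PP_\omega[K\cap A_k=\emptyset,\ K\cap A\ne\emptyset]\,d\omega\le C\int_{U'}\PP_{\omega'}[K\cap T_\eps\ne\emptyset]\,d\omega' .
\]
The right side tends to $0$ with $\eps$, because $K$ is compact and disjoint from $J$.
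\end{proof}

\begin{lemma}\label{rate}
For $y\in\R$ there is a positive Radon measure $\lambda(y)$ on $\{\omega:y\notin\omega\}$ such that $c(A_k)/\hcap(A_k)\to\lambda(y)$ vaguely whenever non-empty hulls $A_k$ shrink to $y$. If a slit $\gamma$ is parametrized by capacity, with maps $g_t$ and driving function $W_t$, then
\begin{equation}\label{integral}
\la c(\gamma[0,T]),\varphi\ra=\int_0^T\la\lambda(W_t),(g_t)_*\varphi\ra\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Put $t_k=\hcap(A_k)$ and $M_k=\lfloor T/t_k\rfloor$. By \eqref{small}, iterating $g_{A_k}$ is a consistent Euler scheme for the equation $\partial_tG=1/(G-y)$. Hence the powers $A_k^{M_k}$ converge to $S^y_T$ inside a half-disc of radius $C\sqrt T$. Fix $\varphi$ and take $T$ small. By \eqref{add},
\[
\la c(A_k^{M_k}),\varphi\ra=\Big\la\frac{c(A_k)}{t_k},\ t_k\sum_{p<M_k}(g_{A_k^p})_*\varphi\Big\ra .
\]
The left side tends to $\la c(S^y_T),\varphi\ra$ by Lemma \ref{cont}. The test function on the right tends uniformly to $\int_0^T(G^y_t)_*\varphi\,dt$, with supports in a fixed compact set. Taking $\varphi\ge0$ equal to $1$ near a given configuration, we see that the positive measures $c(A_k)/t_k$ have locally bounded mass. Any subsequential limit $\lambda_*$ satisfies
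\[
\la c(S^y_T),\varphi\ra=\Big\la\lambda_*,\int_0^T(G^y_t)_*\varphi\,dt\Big\ra .
\]
Thus $\lambda_*=\lim_{T\to0}c(S^y_T)/T$, whatever the sequence and the subsequence. This defines $\lambda(y)$.

Translation invariance gives
\begin{equation}\label{transl}
\la\lambda(y+b),\varphi\ra=\la\lambda(y),\varphi(\cdot+b)\ra .
\end{equation}
So $\lambda(y)$, as a distribution in $\omega$, depends smoothly on $y$. The left side of \eqref{integral} is continuous in $T$ by Lemma \ref{cont}. By \eqref{add}, its right derivative is the integrand, which is continuous. This proves \eqref{integral}.
\end{proof}

\begin{lemma}
For distinct real $x,y\notin\omega$, as distributions in $\omega$,
\begin{equation}\label{comm}
V_x\lambda(y)+\frac{\lambda'(y)}{y-x}-\frac{2\lambda(y)}{(y-x)^2}=V_y\lambda(x)+\frac{\lambda'(x)}{x-y}-\frac{2\lambda(x)}{(x-y)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Consider $I(s,t)=\la c(S^x_s\cup S^y_t)-c(S^x_s)-c(S^y_t),\varphi\ra$. Let $\psi_r$ be the map associated with the hull $G^y_r(S^x_s)$. The slit $r\mapsto G^x_s(S^y_r)$ has driving function $\psi_r(y)$, and its capacity grows at speed $\psi_r'(y)^2$ \cite[Section 5]{LSW}. By \eqref{add} and \eqref{integral},
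\[
I(s,t)=\int_0^t\Big(\psi_r'(y)^2\big\la\lambda(\psi_r(y)),(\psi_r\circ G^y_r)_*\varphi\big\ra-\big\la\lambda(y),(G^y_r)_*\varphi\big\ra\Big)dr .
\]
As $s,t\to0$, the hull $G^y_r(S^x_s)$ shrinks to $x$ and has capacity $s+o(s)$. By \eqref{small}, $\psi_r(z)=z+s/(z-x)+o(s)$ locally uniformly away from $x$, uniformly in $r\le t$. The same holds for the derivatives in $z$. Using \eqref{transl}, we conclude that $I(s,t)/(st)$ tends to the left side of \eqref{comm} tested against $\varphi$. By symmetry it also tends to the right side.
\end{proof}

\begin{lemma}\label{rational}
There are constants $h_a$, with $h_{\bar a}=\overline{h_a}$, and a closed real form $p=\sum_ap_a\,da$ with distributional coefficients, invariant under the maps $\omega\mapsto r\omega+b$, such that
\begin{equation}\label{lambda}
\lambda(y)=\sum_{a\in\omega}\Big(\frac{h_a}{(y-a)^2}+\frac{p_a}{y-a}\Big).
\end{equation}
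\end{lemma}

\begin{proof}
Restrict $\omega$ to a small ball, and fix distinct real $y_1,\dots,y_{N+2}$ that avoid all configurations in it. Put $\Pi(x)=\prod_{a\in\omega}(x-a)$ and $R(x)=\prod_l(x-y_l)$. For $e\in\{0,1\}$, expand
\[
v_e(x):=\frac{x^e\Pi(x)}{R(x)}=\sum_l\frac{w_l}{y_l-x}.
\]
The $w_l$ are smooth in $\omega$. Since $v_e$ vanishes at each $a\in\omega$, we have $\sum_lw_lV_{y_l}=0$. Multiply \eqref{comm} at $y=y_l$ by $w_l$ and sum over $l$. This gives
\[
\lambda'(x)v_e(x)+2\lambda(x)v_e'(x)=\frac{P_e(x)}{\Pi(x)R(x)^2},
\]
where $P_e$ is a polynomial whose coefficients are distributions in $\omega$. Subtracting $x$ times the equation for $e=0$ from the one for $e=1$, we get $2\lambda\Pi^2R=P_1-xP_0$. As $\lambda$ is smooth at the points $y_l$, the polynomial $P_1-xP_0$ is divisible by $R$. So $\Pi^2\lambda$ is a polynomial in $x$. By partial fractions, $\lambda(y)$ is the right side of \eqref{lambda} plus a polynomial $q(y)$. At this stage $h_a$, $p_a$ and the coefficients of $q$ are distributions. They are unique, and hence defined on all of $\LX$.

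Now substitute this expression in \eqref{comm}. A direct computation shows that each of the functions $(y-a)^{-1}$ and $(y-a)^{-2}$ solves \eqref{comm}. What remains is that the expression
\[
\sum_{b\in\omega}\frac1{b-x}\Big(\partial_bq(y)+\sum_{a\in\omega}\Big(\frac{\partial_bh_a}{(y-a)^2}+\frac{\partial_bp_a}{y-a}\Big)\Big),
\]
minus the same expression with $x$ and $y$ exchanged, is a polynomial in $x$ and $y$. Comparing poles gives $\partial_bq=0$, $\partial_bh_a=0$ and $\partial_bp_a=\partial_ap_b$. Finally, $\lambda$ is real, translation invariant, and homogeneous of degree $-2$ in $(\omega,y)$. This forces $q=0$ and gives the remaining claims.
\end{proof}

The next identity will also be used in Section \ref{sec:pos}. Let $\gamma_1,\dots,\gamma_k$ be disjoint slits avoiding $\omega$, each parametrized by its own capacity $t_l\in[0,T_l]$. Let $g_\bt$ be the map associated with $\bigcup_l\gamma_l[0,t_l]$, and let $W_l$ be the image under $g_\bt$ of the tip $\gamma_l(t_l)$. Let $\chi_l$ be the derivative of $g_\bt\circ g_{\gamma_l[0,t_l]}^{-1}$ at the driving point of $\gamma_l$.

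\begin{lemma}\label{multi}
For data with smooth $Z$, and with $\tilde Z$ continued along $\bt\mapsto g_\bt\omega$,
\begin{equation}\label{multieq}
\tilde Z(\omega)\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}F_\omega\Big(\bigcup_{l\in I}\gamma_l\Big)=\int\prod_{a\in\omega}g_\bt'(a)^{h_a}\prod_{l\le k}\chi_l^2\;B_k(g_\bt\omega;W_1,\dots,W_k)\,d\bt ,
\end{equation}
where the integral is over $\prod_l[0,T_l]$.
\end{lemma}

\begin{proof}
Let $J_l(\bt)=\prod_ag_\bt'(a)^{h_a}\prod_{p\le l}\chi_p^2\,B_l(g_\bt\omega;W_1,\dots,W_l)$. Then $J_0(\bt)$ is $\tilde Z(\omega)$ times the value of $F_\omega$ on $\bigcup_l\gamma_l[0,t_l]$. Loewner's equation reads $\partial_{t_l}g_\bt=\chi_l^2/(g_\bt-W_l)$. For $p\ne l$ it gives
\[
\partial_{t_l}W_p=\frac{\chi_l^2}{W_p-W_l},\qquad \partial_{t_l}\log\chi_p=-\frac{\chi_l^2}{(W_p-W_l)^2}.
\]
By \eqref{B}, $\partial_{t_l}J_{l-1}=-J_l$. Integrate one variable at a time.
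\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1]
The space $\LX$ is homotopy equivalent to the space of $m$ distinct labelled points in the plane. So the forms $d\arg(z_i-z_l)$ are a basis of its first cohomology \cite{Arn}, and
\[
p=df+\sum_{i<l}\theta_{il}\,d\arg(z_i-z_l)
\]
for some real distribution $f$ and real constants $\theta_{il}$. By \eqref{lambda} at $N$ distinct points, the $p_a$ are Radon measures. Hence $f\in L^1_{\rm loc}$. Put $Z=e^f$, and define $\beta_j$ ($j<n$), $\alpha_i$, $\sigma_i$ from the $h_a$. The difference $f(r\omega+b)-f(\omega)$ does not depend on $\omega$, so it is a continuous real character of the affine group. It therefore equals $\delta\log r$ for some $\delta$, and we define $\beta_n$ by \eqref{homog}.

Inserting \eqref{lambda} in \eqref{integral} gives, for every slit $A$,
\begin{equation}\label{ae}
c(A)(\omega)=-\log F_\omega(A)\quad\text{for a.e.\ }\omega .
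\end{equation}
Both sides satisfy \eqref{add} and are continuous in $A$ with values in $L^1_{\rm loc}$. So \eqref{ae} holds for every hull. For $A=A(s)$ it shows that $|f\circ g_{A(s)}^{-1}-f|\le C$ a.e.\ near $\omega_*$, uniformly in small $s$. Averaging over $s$ and using \eqref{control}, we see that $f$ is essentially bounded near $\omega_*$.

Next we show that $Z$ is smooth. Take small vertical slits at distinct points $y_1,\dots,y_k$, and $\omega$ in a small ball. Both sides of \eqref{multieq} are then linear in one branch of $\tilde Z$, and the proof of \eqref{multieq} applies to any smooth function in its place. By mollification, \eqref{multieq} holds for our $\tilde Z$ in the sense of distributions. By \eqref{ae}, its left side is a.e.\ equal to $\tilde Z(\omega)\PP_\omega[K\text{ hits every }\gamma_l]\ge0$. Divide by $T_1\cdots T_k$ and let the $T_l$ tend to $0$. We obtain
\begin{equation}\label{Bpos}
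B_k(\,\cdot\,;y_1,\dots,y_k)\ge0
\end{equation}
as a distribution. In particular $B_k$ is a Radon measure. Now $B_k$ is $(-1)^kV_{y_k}\cdots V_{y_1}\tilde Z$ plus a combination of lower derivatives of $\tilde Z$ with smooth coefficients. Let each $y_l$ range over $N$ points, with disjoint ranges for different $l$. By induction on $k$, all derivatives of $\tilde Z$ of order $k$ are Radon measures. By Sobolev embedding, $Z$ has a smooth version. It is positive because $f$ is locally bounded.

For a.e.\ $\omega$, \eqref{ae} holds simultaneously for all the polygonal hulls $A^\eps$. Letting $\eps\to0$, it holds for all hulls. Given any $\omega$, \eqref{control} provides such a good configuration $\omega_0$ with $g_{A(s)}\omega_0=\omega$. Then \eqref{add} and \eqref{cocycle} give the formula at $\omega$.

Finally, any data that represent the family satisfy \eqref{lambda} with $p=d\log\tilde Z$. This determines the exponents, and $Z$ up to a constant.
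\end{proof}

\section{Admissible partition functions}\label{sec:pos}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
Condition (P) is necessary by \eqref{Bpos}. In the setting of (V), the connected set $K$ meets $\gamma$ and does not contain $\gamma(1)$. So it meets $\gamma[0,t]$ for some $t<1$, and (V) is necessary.

Conversely, assume (P) and (V), and fix $\omega$. We construct the part of a fine grid that can be reached from $\R$ without touching $K$. The method is inclusion--exclusion, as in Choquet's theorem on capacities.

Take a square grid of small mesh $\eps$ that has $\R$ as one of its lines, such that no other grid line contains a marked point of $\omega$. Keep its non-real edges in $[-1/\eps,1/\eps]\times[0,1/\eps]$. Call a set $S$ of these edges \emph{rooted} if each of its connected components touches $\R$. Let $[S]$ be the hull whose complement in $\HH$ is the unbounded component of $\HH\setminus S$. Put $F(S)=F_\omega([S])$ if $[S]$ avoids $\omega$, and $F(S)=0$ otherwise. We use the same convention for rooted unions of edges and parts of edges. Let $\partial S$ be the set of edges not in $S$ that have an endpoint in $S\cup\R$, and define
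\[
\pi(S)=\sum_{E\subset\partial S}(-1)^{|E|}F(S\cup E).
\]
For every rooted $S_0$,
\begin{equation}\label{mobius}
\sum_{S\supset S_0}\pi(S)=F(S_0).
\end{equation}
Indeed, this identity is linear in $F$, and the functions $S\mapsto1_{\{S\subset T\}}$ with $T$ rooted form a basis. For such a function, $\pi(S)$ is the indicator that $S\subset T$ and that no edge of $T$ lies in $\partial S$. This is $1_{\{S=T\}}$, so \eqref{mobius} holds.

We claim that $\pi(S)\ge0$. If $[S]$ contains a marked point, all terms vanish. If $[S]$ contains an edge of $\partial S$, the terms cancel in pairs. In the remaining case, shorten each $e\in\partial S$ by $\eta_e>0$ at one end, keeping it attached to $S\cup\R$ by the other end. Also replace $S$ by the hull $S'$ generated by its $\eta$-neighbourhood in the sup norm, with $\eta$ much smaller than all $\eta_e$. Under $g_{S'}$, the parts of the shortened edges outside $S'$ become disjoint slits. By \eqref{cocycle}, Lemma \ref{multi} and (P), the modified alternating sum is non-negative.

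Let $\eta\to0$, and then let the $\eta_e$ tend to $0$ one at a time. The first limit is handled by continuity of $F_\omega$. For each of the others, consider one term containing $e$, and let $H$ be the hull generated by $S$ and the other edges in that term. If $H$ contains $e$ or a marked point, the term does not depend on $\eta_e$. Otherwise $g_H(e)$ is a slit or a crosscut. If it separates marked points, the term tends to $0$ by \eqref{cocycle} and (V). If not, the term converges by continuity. In all cases the limit is the value of $F$ with $e$ complete. This proves the claim.

By \eqref{mobius}, $\pi$ is the law of a random rooted set $S$ with $\PP[S\supset S_0]=F(S_0)$. From the two vanishing cases above, $[S]$ a.s.\ avoids $\omega$ and every edge in $[S]$ belongs to $S$. Let $K_\eps$ be the closure of $\HH\setminus[S]$ in the sphere. It is a continuum containing the marked points.

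Fix a hull $A$ avoiding $\omega$. For small $\eps$, let $S_A$ be the rooted set of non-real edges of the closed grid squares in $\overline\HH$ that meet $A$. Then $K_\eps\cap A=\emptyset$ if and only if $S\supset S_A$. Since $[S_A]\to A$ as $\eps\to0$, we get
\[
\PP[K_\eps\cap A=\emptyset]=F_\omega([S_A])\to F_\omega(A).
\]
Lemma \ref{closure} completes the proof.
\end{proof}

\section{Admissible range of the exponents}\label{sec:range}

We begin with the condition at a single boundary point.

\begin{lemma}\label{zoom}
In a restriction family, $\beta_j\ge5/8$ for all $j$. The exponent attached to a boundary point does not depend on which boundary point is placed at infinity.
\end{lemma}

\begin{proof}
Let $A$ be a hull avoiding $0$. For $j<n$, \eqref{F} gives $F_\omega(x_j+\eps A)\to g_A'(0)^{\beta_j}$ as $\eps\to0$. As $R\to\infty$,
\begin{equation}\label{far}
g_{RA}(a)=Rg_A(0)+g_A'(0)\,a+o(1),\qquad \log Q_{RA}(a,b)\to\log g_A'(0).
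\end{equation}
With \eqref{homog}, this gives $F_\omega(RA)\to g_A'(0)^{\beta_n}$. By Lemma \ref{closure}, the filled scaling limit of $K$ at $x_j$ is the chordal restriction sample of exponent $\beta_j$. So $\beta_j\ge5/8$. A M\"obius change of coordinates acts on this limit by a dilation, possibly composed with $z\mapsto-1/z$, and these maps preserve its law.
\end{proof}

\subsection{Description of the critical measures}

We use the Coulomb gas formalism (see \cite{Dub,KM}), and build the legs of $K$ one boundary at a time as in \cite{Wer04,Wu}. Put $\Delta(v)=v(v+2)/24$, so that $\Delta(u_j)=\beta_j$ and $\Delta(-2-v)=\Delta(v)$.

A \emph{charged domain} is a simply connected domain $D$ with a target $o$ and finitely many other prime ends carrying charges $v_j\ge0$. Let $v$ be the sum of these charges. If $o$ is a prime end, it has charge $-2-v$. If $o$ is an interior point, we fix $\mu\in\R$ and give $o$ the charge $w=-1-(v-\ii\mu)/2$. In half-plane coordinates we then also give $\bar o$ the charge $\bar w$. In both cases the total charge is $-2$. For $D=\HH$ and a hull $A$ avoiding the charges, set
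\[
Z_v=\prod_{\{a,b\}}(a-b)^{v_av_b/12},\qquad C_\HH(A)=\prod_ag_A'(a)^{\Delta(v_a)}\prod_{\{a,b\}}Q_A(a,b)^{v_av_b/12}.
\]
The products run over the finite charged points and over pairs of them. The constant phase of $Z_v$ is chosen to make it positive.

Under a M\"obius change of coordinates that keeps $A$ bounded, $\log Q_A(a,b)$ changes by an expression of the form $\ell(a)+\ell(b)$. The coefficient of $\ell(a)$ in $\log C_\HH(A)$ is $2\Delta(v_a)+v_a(-2-v_a)/12=0$. This includes a point at infinity, where $\log Q_A=0$. So $C_D(A)$ is well defined in every charged domain, and it satisfies the analogue of \eqref{cocycle}. When two boundary charges merge, $C_D(A)$ converges to the corresponding function with the two charges added.

\begin{lemma}\label{step}
Let $y$ be a prime end of charge $v_y\ge3$. There is a random simple curve $\eta$ in $D$ from $y$ to $o$ such that, for every hull $A$ avoiding the charges,
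\begin{equation}\label{stepeq}
C_D(A)=\E\Big[1_{\{\eta\cap A=\emptyset\}}\prod_{D'}C_{D'}(A\cap\overline{D'})\Big].
\end{equation}
Here $D'$ ranges over the one or two components of $D\setminus\eta$. Each has the prime end $o$ as its target and inherits the boundary charges of $D$. The charge at $y$ is replaced by a charge $v_y-3$ immediately to the left of $y$.
\end{lemma}

\begin{proof}
First suppose that $v_y=3$. Let $\eta$ be the SLE$_{8/3}(\underline\rho)$ from $y$ to $o$ with weights $\rho_j=2v_j/3$ at the other boundary charges. If $o$ is an interior point, we take the radial process with constant drift $-\mu/3$. Let $\mathbf P$ be its law in $D$, and $\mathbf P'$ its law in $D\setminus A$. Let $C_t$ be the value of $C_{D\setminus\eta[0,t]}(A)$ when the charge $3$ is placed at the tip.

\emph{The density up to a stopping time.} Take $D=\HH$, with $\infty$ not charged and not in $A$. Direct differentiation gives
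\[
\frac43\,\partial_y^2Z_v+\sum_{b\ne y}\Big(\frac{2\,\partial_b}{b-y}-\frac{2\Delta(v_b)}{(b-y)^2}\Big)Z_v=0 .
\]
So for chordal SLE$_{8/3}$ from $y$ to $\infty$, with maps $g_t$ and driving function $W_t$, the process
\[
N_t=Z_v\big(W_t,(g_t(b))_{b\ne y}\big)\prod_{b\ne y}g_t'(b)^{\Delta(v_b)}
\]
is a positive local martingale. Weighting by $N$ gives $\mathbf P$ up to the localizing times. For $\mu=0$ or a boundary target, this is the coordinate change of \cite{SW}. In disc coordinates, a non-zero $\mu$ multiplies $N_t$ by $e^{-\mu\vartheta_t/8}$ and by a process of finite variation. By Girsanov's theorem this adds the drift $-\mu/3$.

In the same way, $\mathbf P'$ is chordal SLE$_{8/3}$ in $\HH\setminus A$ weighted by the corresponding process $N'$. Before $A$ is hit, chordal SLE$_{8/3}$ in $\HH\setminus A$ has density $g_{g_t(A)}'(W_t)^{5/8}/g_A'(y)^{5/8}$ with respect to the one in $\HH$ \cite{LSW}. Multiplying by $N'_tN_0/(N_tN'_0)$ gives exactly $C_t/C_0$. Let $\tau_k$ be the first time at which $\eta$ is within distance $1/k$ of $o$. By Section \ref{sec:sle}, neither curve meets a force point. So the density of $\mathbf P'$ with respect to $\mathbf P$ up to time $\tau_k$ is
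\[
M_k=1_{\{\eta[0,\tau_k]\cap A=\emptyset\}}\,C_{\tau_k}/C_0 .
\]

\emph{The limit of $C_t$.} Fix a simple curve $\eta$ from $y$ to $o$ that avoids $A$, and suppose that $A$ lies on the side of a single component $D'$. We claim that $C_t\to C_{D'}(A)$ as $\eta(t)\to o$.

Fix $q\in D'$. Let $\psi_t:D\setminus\eta[0,t]\to\HH$ be the conformal map sending $(q,\eta(t))$ to $(\ii,\infty)$. Let $\psi:D'\to\HH$ be the one sending $(q,o)$ to $(\ii,\infty)$. The map $\phi_t=\psi_t\circ\psi^{-1}$ is univalent on $\HH$. It is real on the open interval $I_t$ that corresponds to the part of $\partial D'$ lying on $\partial D\cup\eta[0,t)$, with $o$ removed. These intervals increase to $\R$. By reflection, $\phi_t$ is univalent on $\C\setminus(\R\setminus I_t)$ and fixes $\pm\ii$. By Koebe's distortion theorem the $\phi_t$ form a normal family. Any limit is entire, univalent and fixes $\pm\ii$, so $\phi_t$ tends to the identity locally uniformly.

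Therefore $\psi_t(A)\to\psi(A)$, and the images of the charges on $\partial D'$ other than $o$ converge. The images of $o$, of its mirror point, and of the charges on the other side of $\eta$ lie outside the range of $\phi_t$. So they tend to infinity. Every factor of $C_t$ that involves one of them tends to $1$, and the claim follows.

\emph{Conclusion.} For such $A$, the limit $M_\infty$ is finite $\mathbf P'$-a.s. The Lebesgue decomposition $\mathbf P'=M_\infty\mathbf P+\mathbf P'[\,\cdot\,;M_\infty=\infty]$ gives
\[
d\mathbf P'/d\mathbf P=1_{\{\eta\cap A=\emptyset\}}\,C_{D'}(A)/C_D(A).
\]
This covers all $A$ when $o$ is an interior point. When $o$ is a prime end, $A$ is the disjoint union of two hulls attached to the two arcs between $y$ and $o$. We remove them one after the other and multiply the densities. Taking total masses gives \eqref{stepeq}.

If $v_y>3$, add a force point of weight $2(v_y-3)/3$ immediately to the left of $y$. Let $\tau$ be the exit time of a small ball around $y$. By the Markov property and the previous case, the right side of \eqref{stepeq} equals $\E[C_\tau]$. As the radius tends to $0$, the charges $3$ and $v_y-3$ merge, and $C_\tau\to C_D(A)$ uniformly.
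\end{proof}

Write $\alpha_c(u,\sigma)=(u^2-4)/48-12\sigma^2/u^2$. This function is increasing in $u>0$.

\begin{proposition}\label{critical}
Suppose that all $u_j\ge3$. A restriction family with partition function $Z_v$ exists in each of the following cases:
\begin{enumerate}
\item[(a)] $m=0$ and $u_n=u_1+\dots+u_{n-1}$;
\item[(b)] $m=1$ and $\alpha_1=\alpha_c(u,\sigma_1)$. In this case $z_1$ is a.s.\ not an interior point of $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), take $o=x_n$ and give each $x_j$ with $j<n$ the charge $u_j$. In case (b), take $o=z_1$ and $\mu=24\sigma_1/u$, and give every $x_j$ the charge $u_j$. Then $2\Delta(w)=((u-\ii\mu)^2-4)/48=\alpha_1-\ii\sigma_1$. In both cases $C_\HH(A)$ equals $F_\omega(A)$ with $Z=Z_v$. The relation \eqref{homog} holds because, summing over the finite charged points,
\[
\sum_a\Delta(v_a)+\sum_{\{a,b\}}\frac{v_av_b}{12}=\Delta\Big(\sum_av_a\Big)=\beta_n .
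\]

Apply Lemma \ref{step} at $x_1$, then at $x_2$ in the component that contains it, and so on. This gives simple curves $\eta_j$ from the $x_j\ne o$ to $o$, disjoint except at $o$. The component $D_j$ to the left of $\eta_j$ carries a single charge $u_j-3$, next to $x_j$. In coordinates where this charge is at $0$ and $o=\infty$, we have $C_{D_j}(A)=g_A'(0)^{\Delta(u_j-3)}$. In case (a) there is one more component, where $C=1$.

In each $D_j$, take an independent one-sided sample of exponent $\Delta(u_j-3)\ge0$ from $x_j$ to $o$, attached to $\eta_j$. The hull $A$ can enter $D_j$ only from the other side of its boundary. So by \eqref{stepeq}, the union of the curves and the samples avoids $A$ with probability $C_\HH(A)$. Its filling $K$ belongs to $\Omega_\omega$.

The one-sided samples do not touch the right sides of the curves. Hence points of the complement of $K$ accumulate along the right side of $\eta_1$, and therefore at $o$.
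\end{proof}

\subsection{Construction for all admissible exponents}

\emph{One interior point.} Take a sample $K$ from any family with $m=1$. Add to it an independent Poisson process of loops in $\HH$ surrounding $z_1$, with intensity $t\nu$, and fill. Every loop meets $K$, and only finitely many loops leave a given neighbourhood of $z_1$. So the result belongs to $\Omega_\omega$. By \eqref{loops}, this operation replaces $\alpha_1$ by $\alpha_1-t$ and $Z$ by $(\im z_1)^tZ$. The other exponents do not change. Together with Proposition \ref{critical}(b), this gives all $\alpha_1\le\alpha_c(u,\sigma_1)$.

\medbreak
\emph{No interior point.} If some $u_j$ equals the sum of the others, we place $x_j$ at infinity and use Proposition \ref{critical}(a) and Lemma \ref{zoom}. Otherwise $n\ge3$, $u\ge10$, and $2u_j<u$ for all $j$. Since $u\ge10$ is equivalent to $\alpha_c(u,0)\ge2$, we have just constructed a family $\PP_{x,z}$ with one interior point and $(\alpha_1,\sigma_1)=(2,0)$. Put $e_j=u_j(u+2)/24$ and $E=e_1+\dots+e_n$. The partition function of this family is, up to a constant,
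\begin{equation}\label{Zxz}
Z(x,z)=\prod_{j<l<n}(x_l-x_j)^{u_ju_l/12}\;(\im z)^{E-2}\prod_{j<n}|z-x_j|^{-2e_j}.
\end{equation}
We integrate out the point $z$. The integral $Z(x)=\int_\HH Z(x,z)\,d^2z$ converges near unmarked real points because $E\ge5$. It converges near each $x_j$, including $x_n$, because $2e_j<E$. It is continuous in $x$. Define
\[
\PP_x=\frac1{Z(x)}\int_\HH Z(x,z)\,\PP_{x,z}\,d^2z .
\]
Since $K$ contains $z$, and $|g_A'|^2$ is the Jacobian of $g_A$,
\begin{align*}
Z(x)\,\PP_x[K\cap A=\emptyset]&=\prod_{j<n}g_A'(x_j)^{\beta_j}\int_{\HH\setminus A}|g_A'(z)|^2Z(g_Ax,g_Az)\,d^2z\\
&=\prod_{j<n}g_A'(x_j)^{\beta_j}\,Z(g_Ax).
\end{align*}
Integration raises the degree of homogeneity by $2$, so $\beta_n$ is unchanged. Thus $(\PP_x)$ is the required family.

\medbreak
\emph{Several interior points.} Let $m\ge2$, and fix any exponents with all $\beta_j\ge5/8$. Put $\sigma^0=\sum_i\sigma_i+\sum_{i<l}\theta_{il}$ and $\alpha^0=\alpha_c(u,\sigma^0)$. Let $K_0$ be a sample for the marked points $x_1,\dots,x_n,z_1$ with exponents $(\beta_j)$, $\alpha^0$, $\sigma^0$. We correct the interior exponents by adding one weighted loop.

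Put $a_1=\alpha_1-\alpha^0$ and $t_{11}=\sigma_1-\sigma^0$. For $i>1$ put $a_i=\alpha_i$ and $t_{ii}=\sigma_i$, and for $i<l$ put $t_{il}=\theta_{il}$. Then $\sum_{i\le l}t_{il}=0$. For a loop in $\HH$ that surrounds all the $z_i$, let $\phi$ map its interior conformally onto $\U$ with $\phi(z_1)=0$. Let $L=\max_i|\phi(z_i)|$, and let $Q_\phi$ be the difference quotient of $\phi$.

Normalized univalent functions on $\U$ form a compact family. So there is a continuous increasing function $b$ on $[0,1)$ such that $|\log(Q_\phi(z_i,z_l)/\phi'(z_1))|\le b(L)$ for all loops and all $i,l$. Here we use the continuous branch that vanishes at $(z_1,z_1)$. Define the weight
\[
\mathcal W=e^{-b(L)^2}\prod_i|\phi'(z_i)|^{a_i}\prod_{i\le l}e^{t_{il}\arg Q_\phi(z_i,z_l)} .
\]
Because $\sum t_{il}=0$, it depends neither on the rotation of $\phi$ nor on the continuous branch of $\arg Q_\phi$. The Schwarz lemma and the bound on $Q_\phi(z_1,z_2)$ give
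\[
(2\im z_1)^{-1}\le|\phi'(z_1)|\le e^{b(L)}/|z_1-z_2| .
\]
So $\mathcal W$ is bounded, locally uniformly in $z=(z_1,\dots,z_m)$. The loops in $\HH$ that surround all the $z_i$ have positive $\nu$-mass. This mass is finite, because they surround $z_1$ and leave a fixed neighbourhood of it. Hence $Y(z)=\int\mathcal W\,d\nu$ is positive and finite. It is continuous by dominated convergence, since $\nu$-almost no loop passes through a given point. It is also translation invariant and homogeneous of degree $-\sum_ia_i$.

Sample a loop from $\mathcal W\nu/Y(z)$, independently of $K_0$. By the chain rule and the conformal invariance of $\nu$, it avoids $A$ with probability
\[
\prod_i|g_A'(z_i)|^{a_i}\prod_{i\le l}e^{t_{il}\arg Q_A(z_i,z_l)}\;\frac{Y(g_Az)}{Y(z)} .
\]
The filled union of this loop and $K_0$ lies in $\Omega_\omega$ and has the prescribed exponents.

\subsection{Why can the range not be larger?}

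It remains to prove the inequalities for $m\le1$, where the partition function is unknown. We merge boundary points two at a time. A fixed point argument produces a limit with a pure power law in the merging scale, and this reduces the problem to configurations without moduli.

\begin{lemma}\label{harnack}
For a restriction family with $m\le1$, there is a constant $C$ such that
\[
|\partial_a\log Z|\le C\sum_{b\in\omega,\,b\ne a}\frac1{|a-b|}\qquad\text{for all }\omega\text{ and all }a\in\omega .
\]
\end{lemma}

\begin{proof}
Fix $\omega$, and consider the rational function $\lambda$ of \eqref{lambda}, where now $p_a=\partial_a\log Z$. It is non-negative on $\R$. By \eqref{homog}, $\lambda(y)=\beta_ny^{-2}+O(y^{-3})$ at infinity. So $\Pi^2\lambda$ is a non-negative real polynomial of degree at most $2N-2$. It is therefore the squared modulus, on $\R$, of a polynomial of degree at most $N-1$. This gives complex numbers $r_a$ with
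\[
\lambda(y)=\Big(\sum_a\frac{r_a}{y-a}\Big)\Big(\sum_a\frac{r_a^*}{y-a}\Big),\qquad r_a^*=\overline{r_{\bar a}} .
\]
Comparing coefficients,
\[
h_a=r_ar_a^*,\qquad\beta_n=\Big|\sum_ar_a\Big|^2,\qquad p_a=\sum_{b\ne a}\frac{r_ar_b^*+r_br_a^*}{a-b}.
\]
In particular $|r_{x_j}|^2=\beta_j$. If $m=1$, then both $|r_{z_1}+r_{\bar z_1}|\le\sum_{j\le n}\sqrt{\beta_j}$ and $|r_{z_1}r_{\bar z_1}|=|h_{z_1}|$ are bounded. So all the $r_a$ are bounded in terms of the exponents.
\end{proof}

\begin{proposition}\label{fusion}
Consider a restriction family with $m\le1$, $n\ge2$ and $n+m\ge3$. There is a restriction family with $n-1$ boundary points in which $\beta_{n-1}$ and $\beta_n$ are replaced by a single exponent $\beta'$ at infinity, all other exponents are unchanged, and $u':=\sqrt{24\beta'+1}-1$ satisfies $u'\le u_{n-1}+u_n$.
\end{proposition}

\begin{proof}
Write $\omega=(\omega',x_{n-1})$, fix a base point $\omega'_0$, and put $H=\sum_{a\in\omega'}h_a$. By Lemma \ref{harnack}, the functions $Z(\omega',\rho e^t)/Z(\omega_0',\rho)$ converge locally uniformly to a positive function $Y(\omega',t)$ along some sequence $\rho\to\infty$. This limit has four properties, where $C$ is a fixed constant.
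\begin{enumerate}
\item[(i)] The function $\log Y$ is locally Lipschitz. Almost everywhere, $|\partial_t\log Y|\le C$ and $|\partial_a\log Y|\le C\sum_{b\in\omega',b\ne a}|a-b|^{-1}$.
\item[(ii)] $Y(r\omega'+b,t+\log r)=r^\delta Y(\omega',t)$.
\item[(iii)] For each $(\omega',t)$, the following is the avoidance function of a law on $\Omega_{\omega'}$:
\[
A\mapsto\prod_{a\in\omega'}g_A'(a)^{h_a}\;\frac{Y(g_A\omega',t)}{Y(\omega',t)} .
\]
\item[(iv)] For each $(\omega',t)$, the following is the avoidance function of a law on the sets joining $0,1,\infty$:
\[
A\mapsto g_A'(0)^Hg_A'(1)^{\beta_{n-1}}\;\frac{Y\big(g_A'(0)\omega',\,t+\log(g_A(1)-g_A(0))\big)}{Y(\omega',t)} .
\]
\end{enumerate}
Properties (i) and (ii) follow from Lemma \ref{harnack} and \eqref{homog}. For the other two, put $R=\rho e^t$ and let $K$ have law $\PP_{(\omega',R)}$. The function in (iii) is the limit of $F_{(\omega',R)}(A)$. By \eqref{far} and translation invariance, the function in (iv) is the limit of $F_{(\omega',R)}(RA)$. So Lemma \ref{closure} applies to $K$ and to $K/R$ respectively.

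Let $\mathcal C$ be the set of all positive functions satisfying (i)--(iv). It is a convex cone, because adding two functions corresponds to mixing the laws in (iii) and (iv). It is invariant under shifts in $t$. By Lemma \ref{closure}, it is closed under locally uniform convergence to a positive limit. So by (i), the set $\{Y\in\mathcal C:Y(\omega'_0,0)=1\}$ is non-empty, convex and compact.

By the Schauder--Tychonoff theorem, the map $Y\mapsto Y(\cdot,\cdot+2^{-k})/Y(\omega'_0,2^{-k})$ has a fixed point $Y_k$ in this set. It satisfies $Y_k(\omega',t+2^{-k})=e^{\delta_k2^{-k}}Y_k(\omega',t)$ with $|\delta_k|\le C$. A subsequential limit is an element of $\mathcal C$ of the form $e^{\delta't}Z'(\omega')$.

By (ii), $Z'$ is translation invariant and homogeneous of degree $\delta-\delta'$. By (iii), it is the partition function of a restriction family whose exponent at infinity is $\beta'=H+\delta-\delta'$. The function in (iv) becomes
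\[
g_A'(0)^{\beta'}g_A'(1)^{\beta_{n-1}}\big(g_A(1)-g_A(0)\big)^{\delta'},
\]
and $\beta'+\beta_{n-1}+\delta'=\beta_n$ by \eqref{homog}. This is \eqref{tri} with exponents $(\beta',\beta_{n-1},\beta_n)$. Hence $u'\le u_{n-1}+u_n$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $m=0$. If $n=2$, translation invariance makes $Z$ constant, so $\beta_1=\beta_2$. By induction, Proposition \ref{fusion} gives $u_1\le u_2+\dots+u_n$ for every $n$. By Lemma \ref{zoom}, the same holds with any other index in place of $1$. The bound $u\ge10$ is automatic for $n\ge4$. For $n=3$, $F_\omega$ has the form \eqref{tri}, and the bound was recalled in Section \ref{sec:known}.

Let $m=1$. Applying Proposition \ref{fusion} $n-1$ times, we obtain a family with one boundary point, the same $\alpha_1$ and $\sigma_1$, and $3\le u'\le u$. Its partition function is a multiple of a power of $\im z_1$, so the family is determined by its exponents. We finish with Wu's argument \cite{Wu}. If $\alpha_1>\alpha_c(u',\sigma_1)$, adding loops with intensity $(\alpha_1-\alpha_c(u',\sigma_1))\nu$ gives a family with critical exponents in which $z_1$ is a.s.\ an interior point of $K$. This contradicts Proposition \ref{critical}(b). Hence $\alpha_1\le\alpha_c(u',\sigma_1)\le\alpha_c(u,\sigma_1)$.
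\end{proof}

\subsection{Concluding remarks}

For $n=3$, $m=0$ and $u=10$, our construction adds no loops. The sample then consists of three legs that meet only at a point $z$, whose density is proportional to \eqref{Zxz}. This gives a rigorous form to the description of these measures conjectured in \cite[Section 1.2]{Qian}.

In the chordal case, (V) holds for every $\beta>0$. So the rational functions of Friedrich and Werner \cite{FW} are all non-negative, for real arguments of both signs, if and only if $\beta=0$ or $\beta\ge5/8$.

For fixed exponents, the admissible partition functions form a convex cone, described by (P) and (V). We have not identified its extreme rays, and we have not treated non-zero central charge.

\end{document}
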